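\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathfrak s}
\newcommand{\ts}{\mathfrak t}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\HS}{\mathit{HS}}
\newcommand{\CSD}{\mathit{CSD}}
\newcommand{\Hty}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\Hh}{\widehat{\mathbb H}}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\Cyc}{\mathcal C}
\newcommand{\Lin}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
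\newcommand{\VV}{\mathbb V}
\newcommand{\St}{\mathsf P}
\newcommand{\Ball}{\mathbf B}
\newcommand{\rin}{r_{\mathrm{in}}}
\newcommand{\rout}{r_{\mathrm{out}}}
\newcommand{\sw}{\mathrm{sw}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{The Seiberg--Witten Floer spectra of graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $S^1$-equivariant Seiberg--Witten Floer spectrum of the boundary of any nondegenerate plumbing forest of spheres is a lattice spectrum. This computes the spectrum combinatorially for every graph manifold that is a rational homology sphere, and extends a theorem of Dai, Sasahira and Stoffregen for almost-rational graphs. As an application, lattice homology and monopole Floer homology agree over the integers for all negative-definite plumbings.
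\end{abstract}
\maketitle

\section{Introduction}

Stable homotopy theory entered Seiberg--Witten theory with Furuta's $10/8$-theorem \cite{Fur} and the Bauer--Furuta invariant \cite{BF}. Its three-dimensional counterpart is Manolescu's spectrum $\SWF(Y,\s)$ of a spin$^c$ rational homology sphere \cite{Man03}. Lidman and Manolescu \cite{LM} identified the equivariant homology of this spectrum with monopole Floer homology \cite{KM}. The spectrum itself has been much harder to determine than its homology.

For plumbed manifolds the homology has a combinatorial model, the lattice homology of Ozsv\'ath--Szab\'o \cite{OS} and N\'emethi \cite{Nem05,Nem08}. Zemke \cite{Zem} proved that it agrees with Heegaard Floer homology over $\Z/2$. Dai, Sasahira and Stoffregen \cite{DSS} attached a lattice spectrum to every negative-definite plumbing, and proved that it is equivalent to $\SWF$ when the graph is almost rational (AR). Later work that uses or refines their theorem \cite{KPT,Hak,Jo} stays within this class.

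The restriction is one of dimension. The lattice homology of an AR graph is carried by a path, and a map out of a path requires only Bauer--Furuta maps and homotopies between them. A general graph requires coherent homotopies over cubes of all dimensions. The remark that closes \cite[Section 5]{DSS} leaves open whether these exist, already for squares. The purpose of this paper is to construct them and to prove that the resulting map is an equivalence.

\subsection{Statement of results}

Let $\Gamma$ be a plumbing forest of spheres, with plumbed $4$-manifold $W_\Gamma$ and boundary $Y_\Gamma$. Call $\Gamma$ \emph{nondegenerate} if its intersection form is, that is, if $Y_\Gamma$ is a rational homology sphere. A spin$^c$ structure $\s$ on $Y_\Gamma$ corresponds to an orbit $[k]$ of characteristic covectors. In Section~\ref{sec:def} we define a spectrum $\Hty(\Gamma,[k])$ from the intersection form and its basis of vertices. For negative-definite $\Gamma$ it is the lattice spectrum of \cite[Section 5.1]{DSS}.

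\begin{theorem}\label{thm:main}
For every nondegenerate plumbing forest $\Gamma$ and every spin$^c$ structure $\s$ on $Y_\Gamma$, there is an $S^1$-equivariant stable equivalence
\[
\Hty(\Gamma,[k])\simeq \SWF(Y_\Gamma,\s).
\]
\end{theorem}

There is no condition on the number of bad vertices or on the signature. By plumbing calculus \cite{Neu}, the theorem covers all graph manifolds that are rational homology spheres, with either orientation.

\begin{corollary}\label{cor:Z}
If $\Gamma$ is negative definite, the lattice homology of $(\Gamma,[k])$ with integer coefficients is isomorphic to $\widehat{HM}(Y_\Gamma,\s;\Z)$ as a relatively graded $\Z[U]$-module.
\end{corollary}

Let $S_h$ be the superlevel sets of the weight function, as in Section~\ref{sec:prelim}.

\begin{corollary}\label{cor:split}
For every nondegenerate $\Gamma$, the underlying nonequivariant spectrum of $\SWF(Y_\Gamma,\s)$ is
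$\bigvee_h \Sigma^{2h-b^+(\Gamma)}\,S_h/S_{h+1}$.
\end{corollary}

Like the AR theorem, Theorem~\ref{thm:main} relies on the surgery exact sequence of Sasahira and Stoffregen. We quote it from \cite[Section 3.6]{DSS}, where its proof is referred to a separate manuscript. We do not extend the $\operatorname{Pin}(2)$-equivariant theorem of \cite{DSS}. For general graphs, a $\operatorname{Pin}(2)$-lattice spectrum that is independent of choices has yet to be defined; see \cite[Section 6.1]{DSS}.

\subsection*{Organization}
Section~\ref{sec:overview} defines the lattice spectrum and sketches the proof. Section~\ref{sec:swf} reviews the Floer spectrum and describes it by cycles, on which cobordisms act associatively. Section~\ref{sec:lattice} contains the combinatorial lemmas. The lattice map is constructed in Section~\ref{sec:map}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The analytic proofs are collected in Section~\ref{sec:app}.

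\section{Overview and Sketch of Proof}\label{sec:overview}

\subsection{Preliminaries}\label{sec:prelim}
Write $n_v$ for the framing of a vertex $v$. We identify $v$ with the class of its sphere and with the Poincar\'e dual of that class, and we regard sets of vertices as induced subgraphs. If $\Gamma$ is disconnected, $W_\Gamma$ is a boundary connected sum.

A base point $k_0\in[k]$ identifies $[k]$ with $\Z^\Gamma$ by $x\mapsto k_0+2x$, and we divide $\R^\Gamma$ into unit cubes. The \emph{support} of a cube is its set of directions, and the \emph{slice} through it is the affine subspace that it spans. A \emph{box} is a product of intervals with integer endpoints. Put
\[
w(k)=\frac{k^2-\sign\Gamma}{8},\qquad w(\square)=\min\{w(k): k\text{ is a vertex of }\square\}.
\]
This is half of the weight used in \cite{DSS}. The \emph{slope} in the direction $v$ is the integer
\begin{equation}\label{eq:slope}
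\alpha_v(k)=w(k+2v)-w(k)=\tfrac12(k(v)+n_v),\qquad\text{and}\qquad \alpha_v(k+2u)=\alpha_v(k)+u\cdot v .
\end{equation}
For $h\in w(k_0)+\Z$, let $S_h$ be the union of the cubes of weight at least $h$.

\subsection{The lattice spectrum}\label{sec:def}
For a subcomplex $K\subset S_h$, set
\[
\X(K)=\Sigma^{h\C}\bigcup_{\square\subset K} S^{(w(\square)-h)\C}\wedge\square_+ ,
\]
where a cube is glued to its faces by the standard inclusions $\C^a\subset\C^b$. This spectrum does not depend on $h$, and its geometric fixed points are $\Phi\X(K)=K_+$. A map that does not decrease weights induces a map of these spectra. The induced map is an equivalence if the given map is a homology isomorphism on each superlevel set.

\begin{definition}\label{def:H}
For $h\ll0\ll C$, put $\Hty(\Gamma,[k])=\Sigma^{-b^+(\Gamma)}\,\X(S_h)/\X(S_C)$.
\end{definition}

Corollary~\ref{cor:far} shows that this is independent of $h$ and $C$. If $\Gamma$ is negative definite, then $S_C$ is empty.

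The spectrum $\X(K)$ is the homotopy coend of the filtration $K\cap S_\bullet$ with the sequence of spheres $S^{\bullet\C}$. Nonequivariantly, every map in this sequence is null. Hence there is a nonequivariant equivalence, natural in $K$,
\begin{equation}\label{eq:split}
\X(K)\simeq\bigvee_h\Sigma^{2h}\,(K\cap S_h)/(K\cap S_{h+1}).
\end{equation}
The homology of $\X(K)$ is therefore
\[
\Hh(K)=\bigoplus_q\Hh_q(K),\qquad \Hh_q(K)=\bigoplus_h H_q(K\cap S_h,K\cap S_{h+1}).
\]
It is computed by the complex $\Ch(K)$ of finite sums of cubes, whose differential keeps only the faces of the same weight. We write $\Hh(\Gamma)$ and $\Ch(\Gamma)$ for the whole lattice, summed over all orbits.

\subsection{Outline of proof}

\noindent\emph{A diagram of Floer spectra.} After many blow-ups, the lattice can be replaced by a complex in which the support $I$ of each cube is a union of rational graphs. The boundary of a neighborhood of the spheres in $I$ then has a sphere as its Floer spectrum. These spheres form a coherent diagram $F$ mapping to $\SWF(Y_\Gamma)$. This is in the spirit of the link surgery description of lattice homology in \cite{OSS,Zem}.

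\medskip
\noindent\emph{Constructing the map.} We map $\X(\square)$ to $F(\square)$ by induction on the support. If the support is disconnected, we take a product. If it is a tree with $n$ vertices, the weight varies by at least $(n-1)/2$ on $\square$, and this is exactly enough to make the obstruction group vanish. Two preparations are needed: the index bundles must be trivialized compatibly with products, and $\X$ must be given a multiplicative model.

\medskip
\noindent\emph{The equivalence.} As in \cite{OS,DSS}, we use the exact sequence. We know that the lattice map is compatible with only two of its three maps. A dimension count then allows us to lower framings. We therefore start from very positive graphs, where the lattice map is computed by the reducible solutions. Indefinite graphs thus enter even the proof of the negative-definite case.

\section{Seiberg--Witten Floer Spectra and Cycles}\label{sec:swf}

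\subsection{Review}
All $S^1$-complexes are semi-free. A stable map is an equivalence if it induces isomorphisms on integral homology and on the homology of the fixed points. A spin$^c$ cobordism $(X,\ts)$ with $b_1=0$ between rational homology spheres has a relative Bauer--Furuta map \cite{Man03,Man07,Kha}
\[
\Psi_\ts\colon \Sigma^{\frac18(c_1(\ts)^2-\sign X)\C}\SWF(Y)\to\Sigma^{b^+(X)}\SWF(Y').
\]
Orientation reversal dualizes $\SWF$, and connected sum gives the smash product. A blow-up with $c_1$ equal to $\pm1$ on the exceptional sphere does not change $\Psi_\ts$. See \cite[Section 3]{DSS} for these facts.

Fix a field, and let $\HS(Y)$ be the ordinary nonequivariant homology of $\bigvee_\s\SWF(Y,\s)$ with coefficients in it. This is finite-dimensional. For reasons of degree, only finitely many $\Psi_\ts$ are nonzero on it in the following statement.

\begin{theorem}[Sasahira--Stoffregen; {\cite[Section 3.6]{DSS}}]\label{thm:triangle}
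Let $Y_n$, $n\in\Z$, be the $3$-periodic sequence of manifolds of a surgery triad, all rational homology spheres. There are signs $\epsilon_n(\ts)$, for the spin$^c$ structures on the $2$-handle cobordism from $Y_n$ to $Y_{n+1}$, such that the maps $f_n=\sum_\ts\epsilon_n(\ts)\Psi_\ts\colon\HS(Y_n)\to\HS(Y_{n+1})$ form a long exact sequence.
\end{theorem}

The theorem is stated in \cite{DSS} for any $S^1$-homology theory. The values of the signs will not matter to us; see \cite{QY} for signs in the monopole triangle. Since the ranks are bounded, some $n\in3\Z$ has $\rank f_n\geq\rank f_{n+3}$. So there are signed sums $a'\colon\HS(Y_0)\to\HS(Y_1)$ and $b'\colon\HS(Y_1)\to\HS(Y_2)$ with
\begin{equation}\label{eq:LES}
\ker b'=\im a',\qquad \dim\ker b'+\dim\coker b'\geq\dim\HS(Y_0).
\end{equation}
This is all that we use.

A tree with $n_v<-\deg v$ for all $v$ is rational, and so are blow-ups and connected subgraphs of rational graphs \cite{Nem05}. Call a set of vertices \emph{tame} if all its components are rational.

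\begin{theorem}[{\cite[Section 4.1]{Nem08}, \cite[Theorem 1.1]{DSS}}]\label{thm:rational}
For a rational graph, every nonempty $S_h$ is acyclic, and $\SWF\simeq S^{d\C}$ with $d=\max_{[k]}w$.
\end{theorem}

\subsection{Cycles}
The following definitions adapt Lipyanskiy's idea of a semi-infinite cycle \cite{Lip} to finite-dimensional approximation. Let $Y$ be a disjoint union, possibly empty, of Riemannian spin$^c$ rational homology spheres with flat reference connections. Let $V$ be the Coulomb slice, completed in the Sobolev norm $H^{5/8}$. The Seiberg--Witten flow on $V$ is $\dot\gamma+l\gamma+c(\gamma)=0$, and it decreases the functional $\CSD$. Let $\pi^+$ and $\pi^-$ be the projections to the positive and nonpositive eigenspaces of $l$.

Let $\Sigma_E\subset V$ be the set of initial values of solutions on $[0,1)\times Y$ along which $\CSD\geq-E$. The constants $E$ and $M$ below are always taken larger than the absolute values of the critical values of $\CSD$.

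\begin{definition}
A \emph{linear part} on $Y$ is a bounded equivariant linear map $\Lambda=(\Lambda_f,\Lambda_r)\colon H\to H'\oplus V$ such that $(\Lambda_f,\pi^-\Lambda_r)$ is Fredholm and $\pi^+\Lambda_r$ is compact on $\ker\Lambda_f$. Here $H$ and $H'$ are separable Hilbert spaces, each the sum of an infinite-dimensional trivial representation and an infinite-dimensional complex one of weight one. We write $\ind\Lambda$ for the index of this Fredholm operator.

Let $A$ be a finite based $S^1$-complex. An \emph{$(E,M)$-cycle with source $A$} consists of a linear part, an invariant open set $O\subset(A-*)\times H$, and an equivariant map
\[
(f,r)=\Lambda+R\colon O\to H'\oplus V,
\]
where $R$ is continuous and locally has precompact image. We require that the \emph{zero set}
\[
Z=\{f=0,\ r\in\Sigma_E\}
\]
be compact, and that $\CSD\circ r<M$ on $Z$.
\end{definition}

Families over simplices, with Hilbert bundles and norm-continuous linear parts, form spaces $\Cyc(Y;A)$ of cycles and $\Lin(Y)$ of linear parts. We suppress canonical isomorphisms of Hilbert bundles, as one may by taking nerves of groupoids. By the theorems of Kuiper and Atiyah--J\"anich, the index identifies
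\[
\Lin(Y)=\Lin^\R(Y)\times\Lin^\C(Y)\simeq(\Z\times BO)\times(\Z\times BU).
\]
Cycles pull back along based maps of sources. The $S^1$-fixed part of a cycle is a \emph{real cycle}, defined in the same way with $V^{S^1}$ in place of $V$. To \emph{suspend} a cycle by a representation $\VV$, replace $A$ by $S^\VV\wedge A$ and $f$ by $(f,e)$, where $e\in\VV$ is the new coordinate of the source.

\subsection{Gluing}\label{sec:glue}
Let $(X,\ts)$ be a cobordism from $Y$ to $Y'$ with $b_1=0$, each component having one outgoing boundary component. We allow some components to be collapsed products, on which nothing is done. The \emph{geometric data} on $X$ are:
\begin{itemize}
\item a metric with product collars of length one;
\item a base connection that extends the reference connections;
\item a \emph{gauge slice} $s$.
\end{itemize}
A gauge slice is a right inverse to $d$ on exact imaginary $2$-forms of class $H^{1/8}$, whose values are coexact on $\partial X$. We allow those $s$ which are bounded into $H^{9/8}$ on the pieces of some decomposition of $X$ along rational homology spheres, together with their convex combinations. The double Coulomb gauge of \cite{Kha} is an example. The geometric data form a convex set.

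Let $\Conf(X)$ consist of the pairs $(\omega,\phi)$, where $\omega$ is such an exact form and $\phi\in H^{9/8}(S^+)$. With the usual normalizations, put
\[
\sw(\omega,\phi)=\big(\omega^++F_0^+-q(\phi),\ D_0\phi+\rho(s\omega)\phi\big)\in H^{1/8}(\Lambda^+\oplus S^-).
\]
Products of $H^{9/8}$ sections lie in $H^{1/4}$, and cutting off along a hypersurface is bounded on $H^t$ for $0\leq t<1/2$. So the nonlinear part of $\sw$ is compact. The boundary values $\rin$ and $\rout$ are linear, surjective and independent of $s$.

The reason for these choices is the following. Suppose that $X=X_1\cup X_2$ along rational homology spheres, with concatenated geometric data. Then $\Conf(X)$ is exactly $\Conf(X_1)\times_V\Conf(X_2)$, the target of $\sw$ is exactly the direct sum, and $\sw=(\sw_1,\sw_2)$.

Fix an extension operator from $V$ to configurations supported in the incoming collar. The \emph{push-forward} of a cycle along $X$ has the Hilbert space
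\[
\{(x,u)\in H\oplus\Conf(X):\Lambda_rx=\rin u\},
\]
and the maps $(f,\sw(\tilde u))$ and $\rout u$. Here $\tilde u$ is $u$ plus the extension of the $V$-component of $R$, so that $\rin\tilde u=r$. Cycles on disjoint manifolds also have a product, whose source is the smash product. Products and push-forwards are associative, and they commute with each other and with suspension.

\begin{proposition}\label{prop:glue}
There are a universal constant $e_1>0$ and a constant $e_0>0$, depending only on the metric of $X$ and continuously on it, with the following properties. Put $e=e_0-e_1c_1(\ts)^2$.
\begin{enumerate}
\item The push-forward of an $(E,M)$-cycle is an $(E-e,M+e)$-cycle.
\item A product of $(E_i,M_i)$-cycles is an $(E,\sum M_i)$-cycle if $E_i\geq E+\sum_{j\neq i}M_j$ for all $i$.
\item Products add index bundles, and push-forward adds the index of $X$. In particular, push-forward is an equivalence $\Lin(Y)\to\Lin(Y')$.
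\end{enumerate}
\end{proposition}

Let $n(Y)$ be Manolescu's metric correction term. For disconnected $Y$, let $\SWF(Y)$ be the smash product over the components.

\begin{theorem}\label{thm:realize}
The homotopy fiber of $\Cyc(Y;A)\to\Lin(Y)$ over $\Lambda$ is equivalent to the stable mapping space
\[
\Map^{S^1}\big(A\wedge S^{\ind\Lambda},\ \Sigma^{n(Y)\C}\SWF(Y)\big).
\]
The equivalence is natural in $A$, and compatible with suspension, with relaxing $(E,M)$, and with passing to fixed parts. Push-forward along a cobordism between connected manifolds induces $\Psi_\ts$ on homotopy classes.
\end{theorem}

Both statements are proved in Section~\ref{sec:app}.

\section{Lattice Homology}\label{sec:lattice}

If $v$ is a vertex of $\Gamma$, the slices of the lattices of $\Gamma$ in the directions of $\Gamma-v$ correspond to the spin$^c$ structures $\ts$ on the cobordism from $Y_{\Gamma-v}$ to $Y_\Gamma$. Each slice is a lattice of $\Gamma-v$ with shifted weights. We write $\iota_\ts$ for its inclusion, extended by zero on the other orbits of $\Gamma-v$.

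\subsection{Distant cubes}
Let $\Omega_R$ be the union of the cubes contained in $\{\max_v|x_v|\geq R\}$.

\begin{lemma}\label{lem:far}
Let $\Gamma$ be nondegenerate and $D\geq1$. For large $R$ and all $h$, the inclusion
\[
\X(S_h\cap\Omega_R)/\X(S_{h+D}\cap\Omega_R)\to\X(S_h)/\X(S_{h+D})
\]
is null-homotopic.
\end{lemma}

\begin{proof}
For a box $B$, let $Q(B)$ be the part of the target that lies over $B$. Let $B^{+j}$ be the box enlarged by $j$ in every direction. The form is invertible. So for large $R$, each cube $\square\subset\Omega_R$ has a direction $\pm v$ in which all slopes are at least $D$ throughout $\square^{+(2|\Gamma|+2)}$. For $B\subset\square^{+2|\Gamma|}$, sliding by one unit in that direction is a null-homotopy of $Q(B)\to Q(B^{+1})$.

By induction on $q$, we construct a null-homotopy over each $q$-cube with values in $Q(\square^{+(2q+1)})$. The inclusion and the null-homotopies over the faces give a map $Q(\square)\cup\operatorname{Cone}Q(\partial\square)\to Q(\square^{+2q})$. This becomes null in $Q(\square^{+(2q+1)})$, so it extends there over $\operatorname{Cone}Q(\square)$.
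\end{proof}

\begin{corollary}\label{cor:far}
Let $\Gamma$ be nondegenerate.
\begin{enumerate}
\item Each $\X(S_h)/\X(S_C)$ is a retract of a finite spectrum.
\item $\Hh(\Gamma)$ is finitely generated, and Definition~\ref{def:H} is independent of $h\ll0\ll C$.
\item Attach a leaf $\ell$ of framing $-p$ to a vertex $v$. If $p$ is large, then for each orbit $[k]$ some $\iota_\ts\colon\Hh(\Gamma,[k])\to\Hh(\Gamma\cup\ell)$ is injective, for all coefficients.
\end{enumerate}
\end{corollary}

\begin{proof}
By the lemma, the spectrum in (1) is a retract of its quotient by the part over $\Omega_R$. Taking $D=1$, we see that $\Hh(\Gamma,[k])$ injects into the homology of the finite complex $\Ch(\Gamma,[k])/\Ch(\Omega_R)$. Thus $S_h/S_{h+1}$ is acyclic for large $|h|$, which gives (2).

For (3), choose the slice with $k_0(\ell)\in\{0,1\}$. On a cube of this slice outside $\Omega_R$, the slopes in both directions $\pm\ell$ are negative once $p$ is large. Such a cube does not occur in the differential of a cube with direction $\ell$. So the projection of $\Ch(\Gamma\cup\ell)$ onto these cubes is a chain map to $\Ch(\Gamma,[k])/\Ch(\Omega_R)$. Its composite with $\iota_\ts$ is injective on homology.
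\end{proof}

\subsection{Single cubes}
Call a cube with support $I$ and initial corner $k$ \emph{central} if $|\alpha_v(k)|+2\deg_I(v)\leq-n_v$ for all $v\in I$.

\begin{lemma}\label{lem:cube}
Let $\square$ be a cube with support $I$.
\begin{enumerate}
\item If $I$ is connected, then $2(\max_\square w-\min_\square w)\geq|I|-1$.
\item If $I$ is tame and $\square$ is central, then $\X(\square)\simeq S^{d\C}$, where $d$ is the maximum of $w$ on the slice through $\square$.
\item The vertices of $\square$ of weight at least $h$ span an empty or acyclic subcomplex. So do those of weight at most $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=I_0\sqcup I_1$ be a bipartition, and identify a set of vertices with their sum. By \eqref{eq:slope},
\[
w(k)+w(k+2I)-w(k+2I_0)-w(k+2I_1)
\]
is the number of edges of $I$. This gives (1).

For (2), write $\square=[0,1]^I$. Retract $[-j,j+1]^I$ onto $[-j+1,j]^I$ one face at a time, for $j\geq1$. By \eqref{eq:slope} and centrality, these retractions do not decrease weights. So $\square$ has the same superlevel sets as its slice, up to homotopy. These are empty or acyclic, by Theorem~\ref{thm:rational} and the K\"unneth formula for the lattice complex over $\Z[U]$. The inclusion of a vertex of maximal weight is then the required equivalence.

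For (3), lowering $n_v$ and raising $k(v)$ by the same amount changes $w|_\square$ only by a constant. So we may assume that $I$ is tame and $\square$ is central, and the first claim follows. Reversing the orientation and changing the signs of the vertices in one part of a bipartition replaces $\Gamma$ by the graph $-\Gamma$ with opposite framings, and $w$ by $-w$. This gives the second claim.
\end{proof}

\begin{lemma}\label{lem:positive}
Suppose that $n_v>\deg v$ for all $v$. Then $\Hh(\Gamma,[k];\Z)=\Z$, supported at $q=|\Gamma|$ and $h=\min w$. Also $\SWF(Y_\Gamma,\s)\simeq S^{(\min w)\C}$.
\end{lemma}

\begin{proof}
The bounded open set $O_h=\R^\Gamma-S_h$ is the union of the open cubes that have a vertex of weight less than $h$. By Lemma~\ref{lem:cube}(3) and the homological form of Quillen's Theorem~A, it has the homology of the subcomplex spanned by such vertices. That subcomplex is a superlevel set of the tame graph $-\Gamma$, so it is empty or acyclic. Now use Alexander duality, $H_q(S_h,S_{h+1})\cong H^{|\Gamma|-q}(O_{h+1},O_h)$. The second claim follows from Theorem~\ref{thm:rational} by duality and connected sums.
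\end{proof}

\subsection{Blow-ups and the surgery sequence}\label{sec:blow}
Let $\Gamma_+$ be $\Gamma$ with $n_v$ raised by one, and let $\Gamma'=\Gamma\cup u$ have a new leaf of framing $-1$ at $v$. Blowing down $u$ gives the map $\pi\colon\R^{\Gamma'}\to\R^{\Gamma_+}$ that forgets $x_u$. If $k(u)=2m+1$, then
\begin{equation}\label{eq:blow}
w(k)=w(\pi k)-\tfrac12m(m+1).
\end{equation}
The fibers of $\pi$ over each superlevel set are nonempty intervals, so $\pi$ is an equivalence on superlevel sets, as in \cite{Nem08}.

The chain map in the next lemma is the one in the lattice exact sequences of \cite{Gre,OSS}. We need a version with finite sums and arbitrary signs.

\begin{lemma}\label{lem:cone}
Let $\Gamma-v$, $\Gamma$ and $\Gamma_+$ be nondegenerate. For any signs, the map $b=\sum_\ts\pm\pi\iota_\ts\colon\Hh(\Gamma)\to\Hh(\Gamma_+)$ satisfies, over any field,
\[
\dim\ker b+\dim\coker b=\dim\Hh(\Gamma-v).
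\]
\end{lemma}

\begin{proof}
Fix a cube $\square_0$ in a lattice of $\Gamma-v$. The generators of $\Ch(\Gamma)$ over it are of two kinds. There are copies $f_j$ of $\square_0$, indexed by the value of $k(v)$. There are also cubes $e_\beta=\square_0\times[0,1]$ with direction $v$, indexed by the weight $\beta\in\Z$ of the far face minus that of the near face. Use the same notation for $\Gamma_+$.

A generator has one lift to $\Gamma'$ for each value of $m$ on its near face, and the value on the far face is then $m+1$. The lift survives under $\pi$ exactly when its weight is preserved. By \eqref{eq:blow}, this happens for $f_j$ when $m\in\{-1,0\}$. For $e_\beta$ it happens when $m=-1$, when $m=0$ and $\beta\geq0$, and when $m=-2$ and $\beta\leq0$. So $b$ is induced by the chain map
\[
f_j\mapsto\pm f_j\pm f_{j+1},\qquad
e_\beta\mapsto
\begin{cases}
\pm e_\beta\pm e_{\beta+1}&\beta>0,\\
\pm e_{-1}\pm e_0\pm e_1&\beta=0,\\
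\pm e_\beta\pm e_{\beta-1}&\beta<0.
\end{cases}
\]
This is injective. Its cokernel $Q$ has three generators over each $\square_0$, namely the classes, up to sign, of the $f_j$, of the $e_\beta$ with $\beta\gg0$, and of the $e_\beta$ with $\beta\ll0$. Write $Q=Q_0\oplus Q_+\oplus Q_-$ accordingly.

The signs are constant on each slice parallel to $\Gamma-v$, so the subcomplex $Q_0$ is isomorphic to $\Ch(\Gamma-v)$. Passing to a face of $\square_0$ changes $\beta$ by a bounded amount, so $Q_0\oplus Q_+$ and $Q_0\oplus Q_-$ are subcomplexes. Each is the cone of an isomorphism $Q_\pm\to Q_0$, given by the near face and the far face respectively. Hence $H(Q)\cong H(Q_-)\cong H(Q_0)$, up to shifts.
\end{proof}

\section{The Lattice Map}\label{sec:map}

Fix a nondegenerate forest $G$ and a base point $k_0$. Fix also a box $B\subset\R^G$ and a subcomplex $K\subset B$ whose cubes have tame supports. We suppress overall suspensions by multiples of $\C$.

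\subsection{Homotopy coherent diagrams}\label{sec:operad}
For a nonempty set $I$ of vertices, let $\partial I$ be the set of vertices outside $I$ that are adjacent to it. For connected $J$, choose a regular neighborhood $W_J$ of its spheres. We arrange that $W_J\subset\operatorname{int}W_{J'}$ for $J\subsetneq J'$, and that $W_J$ and $W_{J'}$ are disjoint when $J$ and $J'$ are disjoint and nonadjacent. For general $I$, let $W_I$ be the union over the components. Fix metrics on the manifolds $Y_I=\partial W_I$.

Trivialize the line bundle dual to each sphere outside a thin neighborhood of that sphere. This gives specific spin$^c$ bundles for all $x\in\Z^G$. The bundle on $Y_I$ depends only on the coordinates $x_{\partial I}$.

We organize these manifolds into a colored operad. Its colors are the pairs $(I,x_{\partial I})$, with integer coordinates in the range of $B$. There is one further color $\top$, which stands for the whole plumbed manifold and its boundary $Y_G$. We usually omit $x_{\partial I}$ from the notation.

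Let $I_1,\dots,I_j\subset I$, with $j\geq0$, be pairwise disjoint and nonadjacent. An operation $\theta\colon(I_1,\dots,I_j)\to I$ consists of integer coordinates on $I-\bigcup I_i$, compatible with the colors, and geometric data on $W_I-\bigcup W_{I_i}$. We restrict the metrics to compact convex sets that are closed under composition and independent of $B$. Such sets are obtained inductively as convex hulls.

The spaces of geometric data are contractible, so this operad is equivalent to the discrete one obtained by forgetting them. Algebras and their maps are understood up to coherent homotopy \cite{HA}.

The projections $B_I\subset\R^I$ of $B$ form an algebra $\cL$, in which an operation acts by the inclusion of a slice. Consider the homotopy colimit over the operations into $I$ whose inputs are proper subsets. If $I$ is disconnected, it is all of $B_I$. If $I$ is connected, it is the union of the proper slices. Hence a map out of $\cL$ is built by induction on $|I|$, and the only task is this:
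\begin{equation}\label{eq:task}
\text{for connected $I$, extend from the $(|I|-1)$-skeleton of $B_I$ over the top cubes.}
\end{equation}

On the tame colors and on $\top$, products and push-forwards make the cycles an algebra. To see that the constants can be chosen, fix $E_\top$ depending only on $Y_G$. Then use Proposition~\ref{prop:glue} to choose the $M_I$ in increasing order of $I$, and afterwards the $E_I$ in decreasing order.

Fix $\Lambda\in\Lin(Y_G)$ whose real part is the anti-self-duality operator of the plumbed manifold, and whose complex index is such that its fiber represents $\Sigma^{b^+}\SWF(Y_G,\s)$. For a cube $\square\subset K$ with support $I$, consider the homotopy fiber over $\Lambda$ of
\[
\Cyc(Y_I;A)\to\Lin(Y_I)\to\Lin(Y_G).
\]
The second map is the push-forward determined by the coordinates of $\square$. Together with the suspension maps, these fibers represent a spectrum $F(\square)$. For a vertex we take $Y_I=\varnothing$. So that this case meets our conventions, we add the identity of a fixed Hilbert space to every cycle in this diagram.

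Push-forward makes $F$ a diagram on the face poset of $K$, with a cocone to $\Sigma^{b^+}\SWF(Y_G,\s)$. By Theorems~\ref{thm:rational} and~\ref{thm:realize},
\begin{equation}\label{eq:Fsphere}
F(\square)\simeq S^{d\C},\qquad d=\text{the maximum of $w$ on the slice through }\square .
\end{equation}
Up to equivalence, $F$ and its cocone do not depend on $B$, on the constants, on the reference connections or on $\Lambda$. Indeed, the constants can be compared by Theorem~\ref{thm:realize}, the connections form a contractible space, and the choices of $\Lambda$ form a connected one.

For a real point $b\in B_I$, let $F_b$ be a curvature form in the real class $k_0+2b$ on $W_I$ that vanishes near the boundary. The equation $\omega^++F_b^+=0$ defines a real cycle. The choices are contractible and are preserved by gluing, and at integer points we recover the fixed part of $\sw$. So we obtain a map from $\cL$ to the algebra of real cycles, which we call the \emph{real family}. It gives maps $\square_+\to\Phi F(\square)$. These are equivalences because $W_I$ is negative definite.

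\begin{definition}
An \emph{adapted map} on $K$ is a map of diagrams $\X(\square)\to F(\square)$ that is homotopic to the real family on fixed points. It induces a map $T\colon\X(K)\to\Sigma^{b^+}\SWF(Y_G,\s)$.
\end{definition}

\begin{theorem}\label{thm:adapted}
\begin{enumerate}
\item Adapted maps exist.
\item Let $G_0\subset G$ be nondegenerate. An adapted map restricts, on the part of $K$ in a slice parallel to $G_0$, to an adapted map for $G_0$. The restriction of $T$ is the composite of the map for $G_0$ with $\pm\Psi_\ts$, where $\ts$ is the spin$^c$ structure of the slice.
\item There is a constant $C_0$, independent of $B$ and $K$, such that for $C\geq C_0$ the map $T$ extends over $\X(K)/\X(K\cap S_C)$. On fixed points the extension is represented by
\[
(K,K\cap S_C)\to(H^+,H^+-0),\qquad b\mapsto\operatorname{pr}_{H^+}(k_0+2b),
\]
for a maximal positive subspace $H^+$ of the second real cohomology.
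\end{enumerate}
\end{theorem}

Part (2) follows from the construction. Over such a slice, all push-forwards to $Y_G$ may be taken to pass through $Y_{G_0}$, and the last step is $\Psi_\ts$ by Theorem~\ref{thm:realize}. We now prove (1) and (3).

\subsection{The index bundles}
For a vertex $v$ and an edge $e=uv$, put
\[
q_v=\tfrac12\big(k_0(v)x_v+n_vx_v^2\big)+\text{const},\qquad q_e=x_ux_v+\text{const},
\]
with integer constants that make these nonnegative on $B$. Put
\[
m_I=\sum_{v\in I}q_v+\sum_{e\text{ meets }I}q_e .
\]
As a function of $x_I$, this differs from $w$ by a constant. We extend it to cubes by taking minima. For an operation $\theta$, let $\VV_\theta$ be the sum of the spaces $\C^{q_v}$ for $v\in I-\bigcup I_i$, and of the spaces $\C^{q_e}$ for the edges $e$ that meet $I$ but no $I_i$. Under composition these spaces add.

Let $\theta$ act on the spaces $\Lin^\C(Y_I)$ by product and push-forward, followed by adding $\VV_\theta$ to $H'$. This involves only Dirac operators. It therefore makes sense for all colors, tame or not, with arbitrary reference connections.

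\begin{lemma}\label{lem:linear}
There is a map of algebras $\cL\to\Lin^\C$.
\end{lemma}

\begin{proof}
Let $\cL^{(n)}\subset\cL$ consist of the cubes for which every component of the support has at most $n$ vertices. On $\cL^{(0)}$ the map is given by the operations without inputs. By the index theorem, it takes each color into a single component of $\Z\times BU$. Since $BU$ is simply connected, it extends over $\cL^{(2)}$.

Suppose that the map is defined on $\cL^{(n-1)}$, with $n\geq3$. The color $\top$ gives an obstruction cocycle $o\in C^n(B;\pi_{n-1}BU)$. Call a cochain \emph{local} if it vanishes on cubes with disconnected support, and if its value on a cube with connected support $J$ depends only on the coordinates in $J\cup\partial J$. By Proposition~\ref{prop:glue}(3), the value of $o$ on a cube with connected support is the obstruction to \eqref{eq:task} for that cube. On the other $n$-cubes the map is already defined. So $o$ is local.

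We claim that a local cocycle of degree $n\geq3$ is the coboundary of a local cochain. The cochains of the interval in the direction $v$ split as $\Z\cdot1\oplus(\tilde C_v\xrightarrow{\cong}C^1_v)$, where $\tilde C_v$ consists of the functions that vanish at a base point. The local cochains of positive degree are the sum of those tensor products which have $C^1_v$ on a connected set $J$, have $\tilde C_v$ on a subset $J'\subset\partial J$, and have $1$ elsewhere. The coboundary preserves the subtree $S=J\cup J'$, and $J'$ consists of leaves of $S$. If $|S|\geq3$, then $J'$ can be any set of leaves. The summand for $S$ then has the acyclic complex $\tilde C_v\to C^1_v$ of a leaf as a tensor factor. The summands with $|S|\leq2$ lie in degrees at most two. This proves the claim.

Write $o=\delta\beta$ with $\beta$ local. Locality allows us to change the algebra map by $-\beta$ on the top cubes of the connected colors with $n-1$ vertices. The obstruction then vanishes, and the map extends over $\cL^{(n)}$.
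\end{proof}

\subsection{A multiplicative model}
The standard inclusions $\C^a\subset\C^b$ are not compatible with direct sums, a difficulty noted in \cite[Section 7.3]{DSS}. We avoid it by using divisors in the plane. This is a form of the double loop structure underlying Bott periodicity; compare \cite{Rot}.

For an effective divisor $D$ on $\C$, let $\VV_D$ be the space of rational functions that vanish at infinity and have poles bounded by $D$. Then $\dim\VV_D=\deg D$, and $\VV_D\subset\VV_{D'}$ for $D\leq D'$. If $D$ and $D'$ have disjoint supports, then $\VV_{D+D'}=\VV_D\oplus\VV_{D'}$.

Embed the forest $G$ in $\C$, with vertices $z_v$ and edge midpoints $z_e$. For connected $J$, choose a closed disk $\Delta_J$ that contains exactly those marked points which occur in $m_J$. Regular neighborhoods of subtrees give such disks, nested and disjoint in the same way as the $W_J$. For $\top$, use one disk that contains all of them. Then $\VV_\theta=\VV_{D_\theta}$, where $D_\theta$ is the corresponding sum of terms $q_vz_v$ and $q_ez_e$.

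A \emph{divisor on a cube} $\square\subset B_I$ is an effective divisor with $m_J(\square)$ points in $\Delta_J$ for each component $J$ of $I$, and with no other points. For a subcomplex $K'\subset B_I$, let $\cA_I(K')$ be the realization of the simplicial based space whose $p$-simplices are
\[
\bigvee_{\square_0\supset\dots\supset\square_p}\operatorname{Thom}\Big(\VV_{D_0}\to\{D_0\leq\dots\leq D_p:\ D_i\text{ is a divisor on }\square_i\}\Big).
\]
The wedge runs over chains of cubes of $K'$. Adding divisors, together with $D_\theta$, gives associative operations
\[
S^{\VV_\theta}\wedge\cA_{I_1}(B_{I_1})\wedge\dots\wedge\cA_{I_j}(B_{I_j})\to\cA_I(B_I).
\]

Each space of chains of divisors is a product of symmetric powers of disks, so it is contractible. This has three consequences.
\begin{itemize}
\item Placing all the points at a single point of the disk gives an equivalence $\X(K')\simeq\cA_I(K')$, natural in $K'$, for $I$ connected or $I=\top$.
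\item Each operation is an equivalence onto the part of $\cA_I$ over its slice, and the same holds for subcomplexes.
\item The fixed points of $\cA$ are equivalent to $\cL_+$ as an algebra.
\end{itemize}
In particular, maps out of $\cA$ are also built by \eqref{eq:task}.

\subsection{Proof of Theorem~\ref{thm:adapted}(1)}
Each $\cL(I)$ is contractible. So Lemma~\ref{lem:linear} and the linear part of the real family give a coherent choice of a point in each $\Lin(Y_I)$. We take $\Lambda$ to be the point for $\top$.

For tame $I$, the homotopy fiber of $\Cyc(Y_I;A)$ over the chosen point is represented, as a functor of $A$, by a based $S^1$-space $\cF(I)$. Let $\theta$ act on cycles by product, push-forward and suspension by $\VV_\theta$. By the Yoneda lemma, $\cF$ becomes an algebra with operations
\[
S^{\VV_\theta}\wedge\cF(I_1)\wedge\dots\wedge\cF(I_j)\to\cF(I).
\]
For connected $J$, Theorems~\ref{thm:rational} and~\ref{thm:realize} give $\cF(J)\simeq\Omega^\infty S^{d\C}$, where $d$ is the maximum of $m_J$ on $\Z^J$.

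We construct a map of algebras $\cA\to\cF$ on the tame colors whose fixed part is the real family. By \eqref{eq:task}, we must extend over a top cube $\square\subset B_J$, with $J$ connected. Put $n=|J|$ and $m=m_J(\square)$. The space $\cA_J(\square)$ is obtained from $\cA_J(\partial\square)$ by attaching $S^{m\C}\wedge(\square,\partial\square)_+$. So the obstruction lies in $\pi_{n-1}$ of the fiber of
\[
\Map^{S^1}(S^{m\C},S^{d\C})\to\Map(S^0,S^0),
\]
where the arrow takes fixed points.

After any common suspension, $S^{m\C}$ is obtained from its fixed set by attaching free cells $S^1\times D^i$. Correcting for the suspension, these have $i\leq2m-1$, while the target is $(2d-1)$-connected. Hence the fiber is $2(d-m)$-connected. By Lemma~\ref{lem:cube}(1),
\[
2(d-m)\geq2\big(\max\nolimits_\square w-\min\nolimits_\square w\big)\geq n-1 .
\]
So the obstruction vanishes.

Finally, let $\square\subset K$ have support $I$, and let $\theta\colon I\to\top$ be the operation given by its remaining coordinates. Suspending by $\VV_\theta$ gives
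\[
\X(\square)\simeq S^{\VV_\theta}\wedge\cA_I(\square)\to F(\square).
\]
This is natural in $\square$ because $\cA\to\cF$ and $\cL\to\Lin$ are maps of algebras. It is the required adapted map. \qed

\subsection{Proof of Theorem~\ref{thm:adapted}(3)}
The metrics lie in compact sets, so one constant $e_0$ serves for all operations. For $\square$ with support $I$, let $\ts_\square$ be the spin$^c$ structure on the complement of $W_I$, and put
\[
M(\square)=e_1c_1(\ts_\square)^2-E_\top-e_0\big(1+|G-I|\big).
\]
For $b\in\square\subset S_C$ we have
\[
c_1(\ts_\square)^2\geq(k_0+2b)^2\geq8C-\text{const}.
\]
The first inequality holds because $W_I$ is negative definite. The second holds because a fixed quadratic function differs by a bounded amount from its multilinear interpolation on a unit cube. So if $C$ is large, $M(\square)$ exceeds the absolute values of the critical values on $Y_I$.

We may assume that $M_I\geq M(\square)$. Let $F'(\square)$ be defined like $F(\square)$, but with $M(\square)$ in place of $M_I$. Squares of Chern classes add under gluing. So by Proposition~\ref{prop:glue}, $F'$ is a subdiagram of $F$ over $K\cap S_C$, and by Theorem~\ref{thm:realize} its inclusion is an equivalence.

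The push-forward to $Y_G$ of a cycle in $F'(\square)$ has $\CSD<-E_\top$ on its zero set, which is therefore empty. Cycles with empty zero set and given linear part form a contractible space, as one sees by shrinking $O$. Thus the cocone is null over $K\cap S_C$, and $T$ extends.

The real family at $b$ satisfies $\CSD\leq e_0-e_1((k_0+2b)|_{W_I})^2$. This is less than $M(\square)$ for large $C$, so the real family lies in $F'$. The fixed part of the extension is thus the real family on the whole plumbed manifold, relative to a region where it has no zeros. We may deform its metric to a constant one. Its linear part is injective, and its cokernel is the space $H^+$ of $L^2$ self-dual harmonic forms. Its class is therefore given by projecting $F_b$ to $H^+$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Staircases}
Given $\Gamma$ and a large integer $\nu$, form $G$ by changing every framing to $-\nu$ and attaching $n_v+\nu$ leaves of framing $-1$ at each $v$. This is a blow-up of $\Gamma$. Start at a covector that takes the value $-1$ on the new leaves. For each $v$, consider the infinite lattice path that repeatedly takes one step in the direction $v$ and then one step in the direction of each new leaf at $v$, in order.

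The product of these paths is the \emph{staircase} $\St(\Gamma)\subset\R^G$. By \eqref{eq:blow}, blowing down preserves the weights of its vertices and collapses only edges along which the weight is constant. So $\St(\Gamma)\to\R^\Gamma$ is an equivalence on superlevel sets.

No cube of $\St(\Gamma)$ involves both a vertex and one of its new leaves. Hence all its supports are tame. For one more leaf $u$ at $v$, the same is true of $\St(\Gamma)\times\R_u$. This complex is a model for the lattice of $\Gamma'$, and it contains $\St(\Gamma_+)$. By Section~\ref{sec:blow}, that inclusion is an equivalence on superlevel sets.

Fix a finite list of nondegenerate forests. By Corollary~\ref{cor:far}, each orbit of each graph on the list has boxes $K\subset K'$ such that the image of $\Hh(K)\to\Hh(K')$ maps isomorphically to the homology of the whole lattice, for all coefficients. The slopes on $K'$ do not depend on $\nu$. We can therefore choose $\nu$ so large that all the staircase cubes over these boxes are central. We fix the neighborhoods $W_J$ and the boundary metrics once for the whole list.

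Adapted maps on complexes that contain the staircases over the boxes $K'$ now define
\[
T_\Gamma\colon\Hh(\Gamma)\to\HS(Y_\Gamma).
\]
Call an automorphism $\varphi$ of $\Hh(\Gamma)$ \emph{unipotent} if $\varphi-\mathrm{id}$ strictly lowers the grading $q$.

\begin{lemma}\label{lem:unique}
Any two choices of $T_\Gamma$ differ by a unipotent automorphism of $\Hh(\Gamma)$, up to a sign on each orbit.
\end{lemma}

\begin{proof}
On a central cube, $\X(\square)$ and $F(\square)$ are the same sphere, by Lemma~\ref{lem:cube}(2) and \eqref{eq:Fsphere}. An adapted map has degree one on fixed points, so it is an equivalence there. Over $K'$, two adapted maps thus differ by an automorphism $\varphi$ of the diagram $\X$ that is homotopic to the identity on fixed points.

On each quotient $\X(\square)/\X(\partial\square)$, which is a representation sphere, the degree of $\varphi$ equals its degree on the fixed points, namely one. By \eqref{eq:split}, the image of the $q$-skeleton in homology is $\bigoplus_{j\leq q}\Hh_j$. So $\varphi$ is unipotent on homology. It also preserves the image of $\Hh(K)$. The sign comes from orienting $H^+$.
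\end{proof}

Call $\Gamma$ \emph{good} if $T_\Gamma$ is an isomorphism over every field. By the lemma, this does not depend on the adapted map.

Suppose that $\Gamma-v$ and $\Gamma$ are on the list, and consider finitely many $\ts$. Take the adapted maps for $\Gamma$ over large boxes. Theorem~\ref{thm:adapted}(2), the blow-up formula and Lemma~\ref{lem:unique} give
\begin{equation}\label{eq:nat1}
T_\Gamma\,\iota_\ts\,\varphi_\ts=\pm\Psi_\ts\,T_{\Gamma-v},
\end{equation}
with $\varphi_\ts$ unipotent. If $\Gamma_+$ is on the list, an adapted map on a large part of $\St(\Gamma)\times\R_u$ likewise gives
\begin{equation}\label{eq:nat2}
T_{\Gamma_+}\,\pi\iota_\ts\,\varphi_\ts=\pm\Psi_\ts\,T_\Gamma .
\end{equation}
For reasons of degree, both sides of these identities vanish for all but finitely many $\ts$.

\subsection{The induction}

\begin{lemma}\label{lem:rules}
Suppose that $\Gamma-v$, $\Gamma$ and $\Gamma_+$ are on the list, and that $\Gamma_+$ is good.
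\begin{enumerate}
\item If $\Gamma-v$ is good, then so is $\Gamma$.
\item If $\Gamma$ is good, and on each orbit of $\Gamma-v$ some $\iota_\ts$ is injective, then $\Gamma-v$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
The three boundaries form a surgery triad. Take $a'$ and $b'$ as in \eqref{eq:LES}. By \eqref{eq:nat2}, we have $b'T_\Gamma=T_{\Gamma_+}\tilde b$, where $\tilde b=\sum\pm\pi\iota_\ts\varphi_\ts$. The part of $\tilde b$ that preserves $q$ is a map $b$ as in Lemma~\ref{lem:cone}, and the remainder lowers $q$. So $\rank\tilde b\geq\rank b$, and
\begin{equation}\label{eq:ineq}
\dim\ker\tilde b+\dim\coker\tilde b\leq\dim\Hh(\Gamma-v).
\end{equation}

(1) By \eqref{eq:nat1}, the subspace $\ker b'=\im a'$ lies in the image of $T_\Gamma$. Since $T_{\Gamma_+}$ is an isomorphism, $T_\Gamma$ maps $\ker\tilde b$ onto $\ker b'$, and $T_{\Gamma_+}$ maps $\im\tilde b$ injectively into $\im b'$. Hence
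\[
\dim\HS(Y_{\Gamma-v})\leq\dim\ker b'+\dim\coker b'\leq\dim\ker\tilde b+\dim\coker\tilde b\leq\dim\Hh(\Gamma-v).
\]
The two ends are equal. So both maps, on kernels and on images, are isomorphisms. The five lemma now applies to $T_\Gamma$.

(2) Here $\tilde b$ is isomorphic to $b'$. So \eqref{eq:LES} and \eqref{eq:ineq} give $\dim\HS(Y_{\Gamma-v})\leq\dim\Hh(\Gamma-v)$. By \eqref{eq:nat1}, $T_{\Gamma-v}$ is injective on each orbit, and it respects the decomposition by orbits. So it is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:base}
A graph on the list with $n_v>\deg v$ for all $v$ is good.
\end{lemma}

\begin{proof}
For large $C$, take a box that contains the complement of $S_C$. Theorem~\ref{thm:adapted}(3) gives a map
\[
T\colon\X(\R^\Gamma)/\X(S_C)\to\Sigma^{|\Gamma|}\SWF(Y_\Gamma,\s).
\]
By Lemma~\ref{lem:positive}, both sides have homology $\Z$ in the same degree. Their Borel cohomology groups are thus free of rank one over $\Z[U]$, and $T$ acts on them by an integer, its degree.

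The staircase lies at a bounded distance from the maximal positive subspace $H^2(W_\Gamma;\R)\subset H^2(W_G;\R)$, and this subspace projects isomorphically to $H^+$. So $T$ has degree $\pm1$ on fixed points. By the localization theorem, the degree of $T$ is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first choose a list that avoids degenerate graphs. Let $v_1,\dots,v_n$ be the vertices of $\Gamma$, and let $\nu_0$ exceed all its framings and all the numbers $\deg v_i+2$. For positive integers $p_1,\dots,p_n$, let $\Gamma_j$ denote any graph obtained from $\Gamma$ by attaching, for each $i\leq j$, a leaf $\ell_i$ at $v_i$ with framing $-p_i$ or $-p_i-1$. The list consists of:
\begin{enumerate}
\item[(a)] the graphs $\Gamma_j$, for $0\leq j\leq n$;
\item[(b)] the graphs obtained from some $\Gamma_n$ by deleting some of the $v_i$ and raising the framings of the others to values at most $\nu_0$;
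\item[(c)] the graphs obtained from a graph in (b), in which all remaining $v_i$ have framing $\nu_0$, by deleting some of the $\ell_i$ and raising the framings of the others. An attached $\ell_i$ may be raised to at most $\nu_0$, and an isolated one to at most $-1$.
\end{enumerate}

Choose $p_1\ll p_2\ll\dots\ll p_n$ in succession. We can make each $\Gamma_j$ nondegenerate, and make Corollary~\ref{cor:far}(3) apply to the attachment of $\ell_j$. Up to a nonzero factor, the determinant of a graph in (b) is
\[
\det\big(Q+\operatorname{diag}(1/p_i')\big),\qquad p_i'\in\{p_i,p_i+1\},
\]
where $Q$ runs over a fixed finite set of integer matrices. These are nonzero polynomials in the $1/p_i'$, so they do not vanish for such a choice. In (c), an attached leaf of framing zero cancels its neighbor, and any other attached leaf changes the effective framing of its neighbor by at most one. What remains is diagonally dominant. So every graph on the list is nondegenerate.

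The graphs in (c) with all framings equal to $\nu_0$ are good by Lemma~\ref{lem:base}. Adding an isolated vertex of framing $-1$ preserves goodness. Indeed, in \eqref{eq:nat1} both $\iota_\ts$ and $\Psi_\ts$ are isomorphisms when $c_1(\ts)$ is $1$ on that vertex. By Lemma~\ref{lem:rules}(1) and induction on the vertices and their framings, all graphs in (c) are good. The same induction then shows that all graphs in (b) are good, including the $\Gamma_n$. Lemma~\ref{lem:rules}(2) now removes $\ell_n,\dots,\ell_1$ in turn. Hence $\Gamma$ is good.

Take $h\ll0$ and $C\gg0$, with $C\geq C_0$. By Corollary~\ref{cor:far}(1), the identity of $\X(S_h)/\X(S_C)$ factors up to homotopy through the part over a box. Apply Theorem~\ref{thm:adapted}(3) over a larger box, chosen so that cycles of the first box which bound in the lattice already bound in the second. We obtain a map
\[
\X(S_h)/\X(S_C)\to\Sigma^{b^+}\SWF(Y_\Gamma,\s)
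\]
that induces $T_\Gamma$ on homology. It is an isomorphism on homology over every field, hence over $\Z$, and hence on Borel cohomology. Both sides are retracts of finite semi-free spectra. So by the localization theorem, the map is also an isomorphism on the integral homology of the fixed points. It is therefore an $S^1$-equivalence.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:Z} and~\ref{cor:split}]
Co-Borel chains take $S^{h\C}$ to a free $\Z[U]$-module of rank one, and take the inclusion $S^{h\C}\subset S^{(h+1)\C}$ to multiplication by $U$. A sequence of such modules is determined up to equivalence by its homology. So the co-Borel complex of $\X(S_h)$ is equivalent to the lattice complex of $S_h$. For $h\ll0$ this computes lattice homology. By \cite{LM}, the co-Borel homology of $\SWF$ is $\widehat{HM}$, which gives Corollary~\ref{cor:Z}. Corollary~\ref{cor:split} follows from \eqref{eq:split}.
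\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Compactness and gluing}
The energy identity \cite[Section 4.5]{KM} shows that a solution on $(X,\ts)$ satisfies
\begin{equation}\label{eq:energy}
\CSD(\rout)\leq\CSD(\rin)+e_0-e_1c_1(\ts)^2 ,
\end{equation}
where $e_0$ is controlled by the scalar curvature. The same inequality holds with $\rin$ replaced by any slice of the incoming collar. It also holds for the equation of the real family, with the real class in place of $c_1(\ts)$.

\begin{lemma}\label{lem:compact}
Let $u_n$ be solutions on $X$ of bounded energy, with $\rin u_n$ bounded in $V$. After gauge transformations, they are bounded in $H^{9/8}$ away from the outgoing boundary, and $\pi^-\rin u_n$ is precompact. If $\rin u_n$ converges, then a subsequence converges in $H^{9/8}$ away from the outgoing boundary.
\end{lemma}

\begin{proof}
Remove a thin outgoing collar. By \cite[Theorems 5.1.1 and 5.2.1]{KM}, a subsequence converges, modulo gauge, weakly in $H^1$ and smoothly in the interior. The incoming boundary values subconverge in $H^{1/2}$, where $\CSD$ is continuous. So the energies converge to the energy of the limit, and the same theorems give strong convergence in $H^1$. Pass to the double Coulomb gauge.

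Write $u_n$ as a fixed smooth configuration plus a term that is small in $H^1$. Multiplication $H^1\times H^{9/8}\to H^{1/8}$ is bounded, so the quadratic term has $H^{1/8}$ norm at most $\varepsilon\|u_n\|_{9/8}+C_\varepsilon$. It is absorbed in the Atiyah--Patodi--Singer estimate, whose boundary terms $\pi^+\rin u_n$ and $\pi^-\rout u_n$ are bounded. This gives the $H^{9/8}$ bound.

The quadratic term is then precompact in $H^{1/8}$. The remaining claims follow from the same estimate, and from the compactness of $\pi^-\rin$ on the kernel of the linear operator.
\end{proof}

In particular, $\Sigma_E$ is closed, and $\pi^-$ takes its bounded subsets to precompact sets.

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
On $X$, the linear operator together with $(\pi^+\rin,\pi^-\rout)$ is Fredholm, and $\pi^-\rin$ and $\pi^+\rout$ are compact on the kernel of the linear operator. Modulo compact operators and multiples of the other equations, the matching condition $\Lambda_rx-\rin u$ is thus $(\pi^-\Lambda_rx,-\pi^+\rin u)$. The glued operator is therefore equivalent to the direct sum of the two Fredholm operators. This proves (3), also in families.

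For (1), consider a zero of the push-forward with $\rout\in\Sigma_{E-e}$. By \eqref{eq:energy}, $\CSD\geq-E$ along the incoming collar. So the zero comes from the compact set $Z$, and $\CSD(\rout)<M+e$. The solution on $X$ has bounded energy and extends over an outgoing half-cylinder. By Lemma~\ref{lem:compact}, such solutions form a compact set modulo gauge on all of $X$. The gauge transformation into the slice $s$ is unique up to constants. Its derivative converges piecewise in $H^{9/8}$, so the spinors converge in that slice as well.

For (2), consider a zero of the product, with solutions $\gamma_i$ on $[0,1)\times Y_i$ whose total $\CSD$ is at least $-E$. Either $\gamma_j(0)\in\Sigma_{E_j}$, or $\CSD(\gamma_j)$ falls below $-E_j$. In both cases $\CSD(\gamma_j)$ is eventually less than $M_j$. Hence $\CSD(\gamma_i)\geq-E_i$ for each $i$, and the zero set is a closed subset of the product of the $Z_i$.
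\end{proof}

\subsection{Approximate trajectories}
Let $V_\lambda$ be the span of the eigenvectors of $l$ with eigenvalues in $[-\lambda,\lambda]$, and let $p_\lambda$ be the projection to it. Let $\varphi_t$ be the flow of $-(l+p_\lambda c)$ on $V_\lambda$, cut off outside a large ball.

\begin{lemma}\label{lem:limit}
Let $\lambda_n\to\infty$, and let $\gamma_n\colon[0,t_n]\to V_{\lambda_n}$ be trajectories that are uniformly bounded in $V$. Suppose either that $t_n=\infty$, or that $\gamma_n(t_n)+y_n\in\Sigma_E$ for a bounded sequence $y_n\in V^{<-\lambda_n}$. Then $y_n\to0$, and $\pi^-\gamma_n(0)$ is precompact. For $s_n\in[0,t_n]$, after passing to a subsequence, the following hold.
\begin{enumerate}
\item If $s_n\to\infty$, then $\gamma_n(s_n)$ converges to a point of $\Sigma_E$ that lies on a bounded backward half-trajectory.
\item If $s_n$ is bounded and $\pi^+\gamma_n(0)$ is precompact, then $\gamma_n(0)$ and $\gamma_n(s_n)$ converge to points of $\Sigma_E$ on a common trajectory.
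\end{enumerate}
\end{lemma}

\begin{proof}
The precompactness of $\pi^-$ on bounded subsets of $\Sigma_E$ gives $y_n\to0$, and controls $\pi^-\gamma_n(t_n)$. The map $c$ takes bounded subsets of $V$ to bounded subsets of $H^{-1/4}$. Apply Duhamel's formula forward on positive modes and backward on nonpositive modes. The integral terms are bounded in $H^{3/4-\varepsilon}$, and so are precompact in $V$. The boundary terms are precompact by hypothesis, or by smoothing when the relevant endpoint is at a definite distance. This gives convergence to exact trajectories.

A limit trajectory either remains bounded forever or reaches $\Sigma_E$. Since $\CSD$ decreases, in both cases it lies in $\Sigma_E$.
\end{proof}

The lemma also holds for flows that interpolate between two cutoffs, both at least $\lambda_n$. By Lemma~\ref{lem:compact}, the limits in (1) form a bounded set, on which $\CSD<M$. The limits in (2) form a bounded set if the initial points lie in a fixed compact set.

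The usual bootstrapping shows that the invariant sets in our balls are those of \cite{Man03}. So the choice of Sobolev norm affects neither $\SWF$ nor the maps $\Psi_\ts$.

\subsection{Proof of Theorem~\ref{thm:realize}}
By the Fredholm condition, we can split
\[
H=H_*\oplus H_1'\oplus V^{<-\lambda_0},\qquad x=(x_*,x_1,y),
\]
where $H_*$ is finite-dimensional and $H_1'\subset H'$ has finite codimension, in such a way that
\[
\Lambda x=(x_1,\ y+\beta x_1)+\text{compact}
\]
for a bounded operator $\beta$ into the positive modes. These coordinates can be chosen continuously over a simplex. Changing $r$ by a linear function of $f$ does not change $Z$, so a cycle can be transported from one value of $\beta$ to another. Hence $\Cyc\to\Lin$ is a fibration, and we may fix $\Lambda$. We also note that cycles which have the same zero set, and agree near it, are homotopic by shrinking $O$.

Exhaust $H'$ by finite-dimensional subspaces $H'_\lambda$ that are compatible with $H_1'$. Let $H_\lambda$ be the sum of $H_*$, $H_1'\cap H'_\lambda$ and $V^{[-\lambda,-\lambda_0)}$. Let $x_1^\perp$ and $y^\perp$ be the remaining coordinates. For a map $g=(g_1,g_2)$ from an open subset of $(A-*)\times H_\lambda$ to $H'_\lambda\times V_\lambda$, define its \emph{thickening} to be
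\[
(g_1+x_1^\perp,\ g_2+y^\perp+\beta x_1^\perp),
\]
for $x_1^\perp$ and $y^\perp$ in small balls. It has linear part $\Lambda$.

\medskip
\noindent\emph{Step 1: approximation.} Given a cycle, choose a bounded closed neighborhood $O'$ of $Z$ on which $R$ has precompact image. Extend $R$ equivariantly from $O'$, keeping its image precompact. Let $g$ be the compression of $(f,r)$ to a map from $H_\lambda$ to $H'_\lambda\times V_\lambda$.

For large $\lambda$, the straight line from $(f,r)$ to the thickening of $g$ is a homotopy of cycles on $\operatorname{int}O'$. To see this, take zeros in $O'$ along a sequence $\lambda_n\to\infty$. The first equation makes $x_1$ precompact, and the condition $r\in\Sigma_E$ makes $y$ precompact. So these zeros subconverge to $Z$. Eventually they avoid $\partial O'$ and have $\CSD<M$. For fixed $\lambda$, the same reasoning shows that the zero set is compact.

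\medskip
\noindent\emph{Step 2: the class of a cycle.} Choose a closed ball $\Ball\subset V$ whose interior contains the values of $g_2$ on $O'$, and the two bounded sets of limits described after Lemma~\ref{lem:limit}, with initial points in $r(Z)$. Let $W_\lambda\subset V_\lambda$ be the set of points whose forward orbit stays in $\Ball$.

Consider the points with $g_1=0$ and $g_2\in W_\lambda$. By Lemma~\ref{lem:limit} and the argument of Step 1, for large $\lambda$ they avoid $\partial O'$, and their forward orbits avoid $\partial\Ball$. The same is true with $|g_1|\leq\varepsilon$ for small $\varepsilon$. These are the hypotheses of \cite[Theorem 4]{Man03}. That theorem and its proof give an index pair $(N,L)$, positively invariant relative to $\Ball$, with $N\cap\partial\Ball\subset L$ and $L\cap W_\lambda=\varnothing$, such that $g$ induces a map
\begin{equation}\label{eq:class}
A\wedge S^{H_\lambda}\to S^{H'_\lambda}\wedge N/L .
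\end{equation}
By continuation, exactly as for the relative Bauer--Furuta invariant, its stable class is independent of the choices and depends only on the homotopy class of the cycle.

\medskip
\noindent\emph{Step 3: flowing.} For $t\geq0$, thicken $(g_1,\varphi_tg_2)$ on the set where the orbit of $g_2$ stays in $\operatorname{int}\Ball$ up to time $t$. For large $\lambda$, this is a cycle for every $t$. Indeed, by Lemma~\ref{lem:limit}, its zeros along any sequence $(\lambda_n,t_n)$ subconverge to $Z$. Their orbits have limit points only in $\operatorname{int}\Ball$, with $\CSD<M$.

\medskip
\noindent\emph{Step 4: realizing a map.} Conversely, let $g$ be any equivariant map as in \eqref{eq:class}. An orbit that starts in $L$ leaves $\Ball$ within some time $T_\lambda$. Take $T\geq T_\lambda+\lambda$. Let $z(g)$ be the thickening of $(g_1,\varphi_Tg_2)$, on the open set where $g$ is not the base point and the orbit of $g_2$ stays in $\operatorname{int}\Ball$ up to time $T$.

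The points with $g_1=0$ whose orbit stays in the closed ball up to time $T$ form a compact set. If such an orbit touches $\partial\Ball$, it is then in $L$, so the time is at least $T-T_\lambda\geq\lambda$. By Lemma~\ref{lem:limit}(1), this cannot happen at a zero with $r\in\Sigma_E$ once $\lambda$ is large. The same lemma shows that $y^\perp$ is small and that $\CSD<M$ there. So $z(g)$ is a cycle for all $\lambda$ beyond a threshold that is independent of $g$.

The argument applies equally when the end point of the orbit continues along a bounded half-trajectory of a flow that interpolates between the cutoff $\lambda$ and a larger one. Hence the class of $z(g)$ can be computed at the cutoff $\lambda$. It is $[g]$, because $\varphi_T$ is homotopic to the identity of $N/L$.

\medskip
\noindent\emph{Conclusion.} By Steps 1 and 3, every cycle is homotopic to $z(g)$, where $g$ is its map \eqref{eq:class}. A homotopy of $g$ gives a homotopy of $z(g)$. Every stable map and every stable homotopy is represented at some large $\lambda$. So taking classes is a bijection on $\pi_0$.

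The group $\pi_p$ for the source $A$ is $\pi_0$ for the source $\Sigma^pA$. The functor $\Cyc(Y;-)$ takes inclusions of subcomplexes to fibrations, and pushouts along them to pullbacks. So the fibers and their suspension maps represent a spectrum. A cycle that realizes the identity of a finite model of $N/L$ gives, by the Yoneda lemma, the claimed equivalence. The construction commutes with suspension and with fixed parts, and does not depend on $(E,M)$.

It remains to identify the push-forward. In the push-forward of $z(g)$ along $X$, we can solve for $x_1^\perp$ and $y^\perp$. This leaves the equations
\[
g_1=0,\qquad\sw(u)=0,\qquad\pi^{>\lambda}\rin u=0,\qquad p_\lambda\rin u=\varphi_Tg_2,
\]
with output $\rout u$. By definition, $\Psi_\ts\circ g$ is the smash product of $g$ with the relative invariant of $X$, followed by the duality pairing. The incoming component of the relative invariant is $p_\lambda\rin u$. The pairing takes the difference of its two arguments after flowing them towards each other. The homotopy
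\[
\varphi_{(1-\tau)T}\,g_2-\varphi_{-\tau T}\,p_\lambda\rin u
\]
identifies this composite with the system above. This is the deformation of the duality pairing that begins the proof of the gluing theorem \cite{Man07}, \cite[Section 6]{KLS}, and it uses only that $g$ maps to an index pair. \qed

\end{document}
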